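# Equivalence of Deterministic Pushdown Automata Is Elementary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that language equivalence of deterministic pushdown automata, with ε-moves allowed, is decidable in triply exponential space. Two inequivalent automata are distinguished by a word of at most fourfold exponential length. The best previous upper bound, due to Stirling (2002), was a tower of exponentials whose height grows with the input. As a consequence, bisimilarity of pushdown systems, which is nonelementary in general, is elementary as soon as one of the two systems is deterministic.

## 1. Introduction

The equivalence problem for deterministic pushdown automata (DPDA) was posed by Ginsburg and Greibach [6] and proved decidable by Sénizergues [12]. Stirling [14] gave the first complexity bound, a tower of exponentials of elementary height. Jančar [9, 10] gave simpler proofs of such a bound. To my knowledge it has not been improved. The only known lower bound is P-hardness (see [11, Table 1]). Much better upper bounds are known for subclasses, such as simple grammars [7], finite-turn automata [13] and one-counter automata [2].

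Bisimilarity of pushdown systems is the nondeterministic counterpart of this problem. Benedikt, Göller, Kiefer and Murawski [1] proved that it is nonelementary. It is now known to be Ackermann-complete, by Jančar and Schmitz [11] and Zhang, Yin, Long and Xu [17]. These lower bounds rely on nondeterminism and leave open whether the deterministic problem is nonelementary too.

The tower bound for DPDA comes from the length of words that avoid Zimin patterns. Sénizergues [13] showed that an elementary bound on this length would make DPDA equivalence elementary. Carayol and Göller [3], and Conlon, Fox and Sudakov [4], then proved that the length is nonelementary. Our proof does not use Zimin patterns.

Write $\exp_0(n)=n$ and $\exp_{k+1}(n)=2^{\exp_k(n)}$.

**Theorem 1.** *Let $M_1,M_2$ be DPDA of total size $n$, with ε-moves allowed.*

*(a) If $L(M_1)\ne L(M_2)$, then some word of length at most $\exp_4(n^{O(1)})$ belongs to exactly one of the two languages.*

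*(b) Whether $L(M_1)=L(M_2)$ is decidable in space $\exp_3(n^{O(1)})$.*

**Corollary 2.** *The following problems are in 3-EXPSPACE:*

*(a) strong bisimilarity of an arbitrary pushdown system with a deterministic one;*

*(b) equality of the trees generated by two first-order recursion schemes.*

Thus the lower bound of [1] needs nondeterminism in both systems. Part (b) contrasts with a recent preprint showing undecidability for schemes of order four [16].

### Method

We follow a shortest distinguishing word with an auxiliary machine, the *checker*, which keeps the two compared configurations on a shared stack. As long as a stack cell stays covered, the checker's options do not depend on what lies below it. A dimension argument shows that, from a given start, only exponentially many behaviours above the cell can occur, however long they last.

The difficulty arises when one side consumes the cell and the other does not. The cell then records the other side in a table. If the situation recurs, the checker compares the new side with the recorded one instead of looking below the cell.

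A rule based on table sizes controls when tables may be used and extended. Under this rule, our bound on the number of possible tables is only cubed with each additional entry. A table has at most exponentially many entries, so there are at most triply exponentially many tables. This in turn bounds the height of the stack.

Several ingredients are classical. Balancing (Section 4) goes back to Valiant [15]. Balancing, equivalence levels, and the elimination of a variable by solving a recursive equation are central to [12, 14, 9]. Reusing earlier pairs by transitivity is in the spirit of Hopcroft and Karp [8]. The new ingredients are the weighted triangular form of elimination (Lemma 3), the tables with their waking rule, and the counting argument.

## 2. Preliminaries

Throughout, *exponential* means at most $2^{n^{O(1)}}$.

### Normal form

We use one automaton $M$ with states $Q$, stack alphabet $\Gamma\ni\bot$ and nonempty input alphabet $\Sigma$. Stacks are written top first. A *mode* is a pair $qX\in Q\times\Gamma$. Each mode is of one of two kinds.

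- A *silent* mode has a single rule $qX\xrightarrow{\varepsilon}p$, which pops $X$.
- A *reading* mode has exactly one rule $qX\xrightarrow{a}p\gamma$ for each $a\in\Sigma$. It is marked accepting or rejecting.

The modes $q\bot$ are reading, and their right-hand sides end in $\bot$. For $\alpha$ ending in $\bot$, a word belongs to $L(q\alpha)$ if reading it from $q\alpha$, with all available silent moves, leads to an accepting top mode.

The following standard polynomial-time construction gives such an $M$ with $L(M_i)=L(q_i\bot)$.

Take the disjoint union of $M_1$ and $M_2$, accepting by final states. Add $\bot$, start states $q_1,q_2$, and a rejecting sink for missing rules. Add a control bit recording whether a final state has been visited since the last input letter. For each mode $qX$ with an ε-rule, consider its maximal ε-computation.

- If it erases $X$, replace it by one silent rule.
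- If it halts with a nonempty stack, that stack has polynomial height, since otherwise a repeated mode would force divergence. Make $qX$ reading by composing the computation with the next input rule.
- If it diverges, make $qX$ reading, with all rules leading to the sink.

A reading mode is accepting when the bit is set, or becomes set during its ε-computation.

Let $g\ge1$ bound the lengths $|\gamma|$ in rules, and put $N=|Q|^2|\Gamma|$.

### Contexts

A *context* over a set $V$ of variables is a possibly infinite tree. Each node either has label 0 or 1 and one child for each $a\in\Sigma$, or is a leaf labelled by a variable. Nodes are addressed by words, and $T/u$ is the subtree at $u$.

We identify languages with contexts without variables. For a language, $T/u$ is the left quotient. A substitution $\sigma$ replaces each $x$-leaf by $\sigma_x$, and the result is written $T\sigma$.

The *equivalence level* $\mathrm{el}(S,T)$ is the least depth at which $S$ and $T$ have different labels, or $\infty$ if $S=T$. For languages it is the length of a shortest distinguishing word. Let $\|T\|_x$ be the least depth of an $x$-leaf of $T$, or $\infty$ if there is none. The following facts are immediate from the definitions:

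$$\mathrm{el}(S,U)\ge\min\{\mathrm{el}(S,T),\mathrm{el}(T,U)\},\quad\text{with equality if these two differ};\tag{1}$$

$$\mathrm{el}(S\sigma,T\sigma)\ge\mathrm{el}(S,T);\tag{2}$$

$$\mathrm{el}(S,T)\le|u|+\mathrm{el}(S/u,T/u)\quad\text{for languages }S,T;\tag{3}$$

$$\mathrm{el}(T\sigma,T\tau)=\min_x\big(\|T\|_x+\mathrm{el}(\sigma_x,\tau_x)\big).\tag{4}$$

For $q\in Q$ and $\beta\in\Gamma^*$, the context $[q\beta]$ over the variable set $Q$ describes the computations from $q\beta$. Its node $u$ is a $p$-leaf if reading $u$, with all silent moves, empties the stack in state $p$. Every other node carries the mark of the top mode reached. Thus
$$L(q\beta\alpha)=[q\beta]\sigma,\qquad\text{where }\sigma_p=L(p\alpha).$$
We abbreviate $\|[q\beta]\|_p$ to $\|q\beta\|_p$.

For each mode $A$ and state $p$ with $\|A\|_p<\infty$, fix the address $w_{A,p}$ of a $p$-leaf of $[A]$ of least depth. There are at most $N$ finite values $\|A\|_p$. Each positive one is 1 plus a sum of at most $g$ smaller ones. Hence $|w_{A,p}|\le(g+1)^N$.

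## 3. A dimension lemma

The next lemma is an analogue of the fact that a triangular matrix with nonzero diagonal has full rank. Its bound does not depend on the contexts or on the weights.

**Lemma 3.** *Let $V$ be finite. For $1\le i\le m$, let $S_i,T_i$ be contexts over $V$, let $k_i$ be an integer, and let $\sigma^i$ substitute languages for the variables. Put*
$$\varphi_i(\sigma)=k_i+\mathrm{el}(S_i\sigma,T_i\sigma),\qquad e_j=\varphi_j(\sigma^j).$$
*Suppose that all $e_j$ are finite, and that $\varphi_i(\sigma^j)\ge e_j$ for all $i,j$, with strict inequality when $i<j$. Then $m\le|V|+1$.*

*Proof.* We use induction on $|V|$, and may assume $m\ge1$. Put $\mu_i=k_i+\mathrm{el}(S_i,T_i)$. By (2), $\mu_i\le e_i<\infty$. Let $h$ be the least index minimising $\mu_h$. Let $u$ be a shortest address at which $S_h$ and $T_h$ have different labels.

Suppose that neither label is a variable, as must be the case when $V=\emptyset$. Then $\varphi_h$ is constantly $\mu_h$. For every $j$,
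$$\mu_h=\varphi_h(\sigma^j)\ge e_j\ge\mu_j\ge\mu_h,$$
so equality holds throughout. Equality in the first inequality excludes $j>h$, and equality in the last excludes $j<h$. Thus $m=1$.

Otherwise we may assume that $S_h/u$ is a variable $x$ and that $T_h/u=U\ne x$. All occurrences of $x$ in $U$ have positive depth. Repeatedly substituting $U$ for $x$ therefore converges to a context $U^*$ without $x$. Let $\theta$ replace $x$ by $U^*$ and fix the other variables. Then $U\theta=U^*$.

For a substitution $\sigma$ of languages, let $\tilde\sigma$ agree with $\sigma$ except that $\tilde\sigma_x=U^*\sigma$. Then $T\tilde\sigma=(T\theta)\sigma$ for every $T$. Put $\rho=\mathrm{el}(\sigma_x,U\sigma)$. By (3),
$$\rho\ge\varphi_h(\sigma)-\mu_h.\tag{5}$$
Since $U\tilde\sigma=\tilde\sigma_x$, facts (1) and (4) give
$$\mathrm{el}(\sigma_x,\tilde\sigma_x)\ge\min\{\rho,\ 1+\mathrm{el}(\sigma_x,\tilde\sigma_x)\}.$$
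Hence $\mathrm{el}(\sigma_x,\tilde\sigma_x)\ge\rho$. We claim that for every $i$,
$$\min\{\varphi_i(\sigma),\ \mu_i+\rho\}=\min\{\varphi_i(\tilde\sigma),\ \mu_i+\rho\}.\tag{6}$$

Consider a word $v$ with $|v|<\mathrm{el}(S_i,T_i)+\rho$. Suppose that it passes through an $x$-leaf of $S_i$ or $T_i$ of depth less than $\mathrm{el}(S_i,T_i)$. Then this leaf belongs to both contexts, so $v$ distinguishes their instances under neither substitution. Otherwise, fewer than $\rho$ letters of $v$ remain after any $x$-leaf on its path. Changing $\sigma$ to $\tilde\sigma$ then affects the membership of $v$ on neither side. This proves (6).

Now take $\sigma=\sigma^j$ and $i,j\ne h$. By (5),
$$\mu_i+\rho\ \ge\ \varphi_h(\sigma^j)+(\mu_i-\mu_h)\ \ge\ e_j.$$
The last inequality is strict if $h<j$ or $i<h$. One of these holds whenever $i\le j$. By (6), the number $\varphi_i(\tilde\sigma^j)$ is therefore at least $e_j$, equals $e_j$ if $i=j$, and exceeds $e_j$ if $i<j$.

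So the $m-1$ pairs $(S_i\theta,T_i\theta)$ with $i\ne h$ satisfy the hypotheses over $V\setminus\{x\}$. By induction, $m-1\le|V|$. ∎

## 4. Balancing

For a mode $A$ and a language $T$, define
$$\delta_A(T)=\mathrm{el}([A]\tau,T),\qquad\text{where }\tau_p=T/w_{A,p}.$$
Here and below, $p$ ranges over the states with $\|A\|_p<\infty$. The number $\delta_A(T)$ measures how closely $T$ resembles an instance of $[A]$. It is $\infty$ if $A$ is silent.

**Lemma 4.** *Let $\sigma$ substitute languages for $Q$, and let $e=\mathrm{el}([A]\sigma,T)$. Then*
$$e=\min\Big\{\delta_A(T),\ \min_p\big(|w_{A,p}|+\mathrm{el}(\sigma_p,T/w_{A,p})\big)\Big\}.$$
*If $\delta_A(T)>e$, then every shortest word distinguishing $[A]\sigma$ from $T$ passes, for some $p$, through a $p$-leaf of $[A]$ of depth exactly $\|A\|_p$.*

*Proof.* Let $\mu$ be the inner minimum. By (3), $\mu\ge e$. By (4), $\mu=\mathrm{el}([A]\sigma,[A]\tau)$. Now (1) gives both $\delta_A(T)\ge e$ and $e\ge\min\{\delta_A(T),\mu\}$. This proves the formula.

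Suppose that $\delta_A(T)>e$. A distinguishing word of length $e$ then also distinguishes $[A]\sigma$ from $[A]\tau$. So it has the form $uv$, where $u$ is a $p$-leaf and $v$ distinguishes $\sigma_p$ from $\tau_p$. We get
$$e=|u|+|v|\ge\|A\|_p+\mathrm{el}(\sigma_p,\tau_p)\ge\mu\ge e,$$
and hence $|u|=\|A\|_p$. ∎

We next define the *options* of a reading mode $A$. Take a rule $A\xrightarrow{a}p_0X_1\cdots X_k$, a number $0\le i\le k$, and states $p_1,\dots,p_i$ for which
$$y=a\,w_{p_0X_1,p_1}\cdots w_{p_{i-1}X_i,p_i}$$
is defined.

- If $i<k$ and $A'=p_iX_{i+1}$ is reading, then $(y,A')$ is an option. Its cost at a language $T$ is $|y|+\delta_{A'}(T/y)$.
- If $i=k$, then $y$ is a $p_k$-leaf of $[A]$, so $w=w_{A,p_k}$ is defined. Then $(y,w)$ is an option. Its cost at $T$ is $|y|+\mathrm{el}(T/w,T/y)$.

**Lemma 5.** *Every option of $A$ has cost at least $\delta_A(T)$. If $0<\delta_A(T)<\infty$, then some option has cost exactly $\delta_A(T)$.*

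*Proof.* There is nothing to prove if $\delta_A(T)=0$. Otherwise $\delta_A(T)$ is the minimum, over the rules of $A$, of
$$1+\mathrm{el}([p_0X_1\cdots X_k]\tau,\ T/a).$$
Expand this by the formula of Lemma 4, successively for $X_1,\dots,X_k$. The resulting terms are the costs of the options, together with infinite terms coming from silent modes. ∎

Let $Z$ consist of ε and all suffixes of the words $w_{A,p}$ and of the words $y$ in options. It has exponentially many elements, each of exponential length.

## 5. The checker

The checker is a nondeterministic machine that searches for a difference between $L(q_1\bot)$ and $L(q_2\bot)$.

### 5.1 Data

**Cells.** A *key* is a tuple $(q,z,p,\beta)\in Q\times\Sigma^*\times Q\times\Gamma^*$. A *cell* consists of a stack symbol, a flag (*awake* or *asleep*), and a table. A *table* is a finite sequence of *entries* $(\kappa,\pi)$ with distinct keys $\kappa$. Here $\pi$ is a list of cells, called a *stored list*. This definition is inductive: cells are finite nested objects and are copied by value.

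The *rank* of a table, or of its cell, is the number of entries. Lists are written top first, and $\bar\pi$ is the word of stack symbols of a list $\pi$.

**Sides.** A *side* is a tuple $(q,\beta,z;\pi)$. The triple $(q,\beta,z)\in Q\times\Gamma^*\times\Sigma^*$ is its *head*, the word $z$ is its *pending input*, and $\pi$ is its *private list* of cells. Over a list $\ell$, the side denotes the language
$$L(q\,\beta\,\bar\pi\,\bar\ell)/z.$$

To *settle* a side, repeat the following operations for as long as one applies.

- If the top mode of $q\beta$ is silent, apply its rule.
- If that mode is reading and $z\ne\varepsilon$, remove the first letter of $z$ and apply the rule for that letter.
- If $\beta=\varepsilon$ and $\pi$ is nonempty, remove the top cell of $\pi$ and let $\beta$ be its symbol.

Settling terminates and preserves the language. A settled side is of one of two kinds:

- *ready*: $z=\varepsilon$ and the top mode of $q\beta$ is reading;
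- *exiting*: $\beta$ and $\pi$ are both empty.

To *load* a cell into an exiting side is to set $\beta$ to the cell's symbol.

**Positions.** A position has a *common list* $\ell$ and one or two settled sides, interpreted over $\ell$.

- A *free position* $(s,s';\ell)$ has two sides. Its *value* is the equivalence level of their languages.
- A *tied position* $(A,s;\ell)$ has a reading mode $A$ and one side, whose private list is empty. Its *value* is $\delta_A(T)$, where $T$ is the language of $s$.

We write $\mathrm{val}(C)$ for the value of a position $C$. The initial position is free. Its sides are $(q_1,\bot,\varepsilon;\varepsilon)$ and $(q_2,\bot,\varepsilon;\varepsilon)$, and its common list is empty.

A position is *final* if all its sides are ready and its value is 0. This can be read off from marks. In a free position the two top modes must have different marks. In a tied position, $A$ and the top mode must have different marks.

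### 5.2 Steps

Steps are taken from non-final positions. Each step has a *weight*, which is 0 unless stated otherwise. The following five cases are exhaustive and disjoint.

**1. All sides are exiting.**

- **Pop.** Remove the top cell of $\ell$ and load it into every side.

**2. The position is tied, its side is ready, and $|\beta|\ge2$.**

- **Push.** Remove the last symbol of $\beta$. Put a new awake cell with this symbol and an empty table on top of $\ell$.

**3. The position is $(A,(q,X,\varepsilon;\varepsilon);\ell)$, with a ready side and $X\in\Gamma$.**

- **Round.** Choose an option of $A$. An option $(y,A')$ leads to the tied position $(A',(q,X,y;\varepsilon);\ell)$. An option $(y,w)$ leads to the free position $((q,X,w;\varepsilon),(q,X,y;\varepsilon);\ell)$. The weight is $|y|\ge1$.

**4. The position is free and both sides are ready.** Choose one of the following.

- **Tie.** Choose a side, and let $A$ be its top mode. If the other side is $(p,\beta,\varepsilon;\pi)$, go to $(A,(p,\beta,\varepsilon;\varepsilon);\pi\ell)$.
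- **Read.** Choose $a\in\Sigma$ and make it the pending input of both sides. The weight is 1.

**5. The position is free, with an exiting side $(q,\varepsilon,z;\varepsilon)$ and a ready side $(p,\beta,\varepsilon;\pi)$.** Let $\kappa=(q,z,p,\beta)$, and let $c$ be the top cell of $\ell$.

- **Compare.** This applies if $c$ is awake and has an entry $(\kappa,\pi_0)$. Choose $p'$ with $\|p\beta\|_{p'}<\infty$ and go to
$$((p',\varepsilon,\varepsilon;\pi_0),\ (p',\varepsilon,\varepsilon;\pi);\ \ell).$$
The weight is $\|p\beta\|_{p'}\ge1$.
- **Cross.** This applies otherwise. If $c$ is awake, first append $(\kappa,\pi)$ to its table and put it to sleep. In either case, move $c$ from the top of $\ell$ to the bottom of the ready side's private list, and load it into the exiting side.

After every step the sides are settled. If the resulting position is tied, we then apply the following rule.

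> **Waking rule.** Every cell of $\ell$ whose rank exceeds the ranks of all cells above it becomes awake.

For every side, the word $\beta\bar\pi\bar\ell$ always ends in $\bot$. So $\ell$ is nonempty whenever a step needs its top cell.

We fix an order on the choices in each case. Order the options of each mode, the states, the letters and the two sides arbitrarily. In case 4, **both Tie choices precede all Read choices**.

### 5.3 Correctness

We regard a private list as resting on $\ell$, and a stored list as resting on the cell whose table contains it. The *base* of a cell is the word formed by its symbol followed by the symbols of all cells beneath it.

For a cell with base $\alpha$, the *precision* of an entry $((q,z,p,\beta),\pi)$ is
$$\mathrm{el}\big(L(q\alpha)/z,\ L(p\beta\bar\pi\alpha)\big).$$
This is the value of the position in which the entry was made. No step changes the base of a cell, and a copy has the same base as its original. So precisions never change.

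For an integer $e$, call a position *$e$-safe* if:

- its value is at least $e$;
- every entry in it, at any depth of nesting, has precision at least $e$;
- if it is free, every entry in the table of an awake cell of $\ell$ has precision greater than $e$.

**Lemma 6.** *Let $C$ be $e$-safe.*

*(a) If a step of weight $k$ leads from $C$ to $C'$, then $C'$ is $(e-k)$-safe. If moreover $\mathrm{val}(C)>e$, then $\mathrm{val}(C')>e-k$.*

*(b) If $C$ is not final and $\mathrm{val}(C)=e$, then some step from $C$, of weight $k$ say, leads to a position of value $e-k$.*

*Proof.* We first prove the assertions about values. Pop, Push and Cross preserve the value.

Round, Tie and Read satisfy $\mathrm{val}(C)\le k+\mathrm{val}(C')$, by Lemma 5, Lemma 4 and (3) respectively. A non-final position in case 3 or 4 has positive value. If that value is finite, some Round or Read choice therefore gives equality.

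For Compare, let $T$ and $T_1$ be the languages of the exiting and the ready side. Put $T_0=L(p\beta\bar\pi_0\bar\ell)$. Safety gives $\mathrm{el}(T,T_0)>e$. By (1), $\mathrm{el}(T_0,T_1)$ equals $e$ if $\mathrm{val}(C)=e$, and exceeds $e$ if $\mathrm{val}(C)>e$. By (4), $\mathrm{el}(T_0,T_1)$ is the minimum of $k+\mathrm{val}(C')$ over the choices of $p'$.

It remains to check the conditions on entries. Only Cross makes a new entry, and its precision is $\mathrm{val}(C)\ge e$. So all entries of $C'$ have precision at least $e$. This suffices if $k>0$ or $C'$ is tied. Otherwise the step is a Pop or Cross between free positions. Then no cell wakes, and any new entry belongs to an asleep cell. ∎

Suppose that $L(q_1\bot)=L(q_2\bot)$. Then the initial position is $e$-safe for every $e$. By Lemma 6(a), every reachable position has value $\infty$, so **no final position is reachable**.

From now on suppose that
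$$e_0=\mathrm{el}(L(q_1\bot),L(q_2\bot))<\infty.$$
Call a step from $C$ to $C'$ of weight $k$ *tight* if $\mathrm{val}(C)=k+\mathrm{val}(C')$. The **canonical run** starts at the initial position and always takes the first tight choice. By Lemma 6, each of its positions $C$ is $\mathrm{val}(C)$-safe, and the run can continue unless $C$ is final.

The canonical run is finite. It has at most $e_0$ steps of positive weight. A sequence of weight-zero steps consists of Pops and Crosses in free positions, at most one Tie, Pops in tied positions, and then Pushes. Pops and Crosses shorten $\ell$, and Pushes shorten $\beta$. So the run ends in a final position.

The algorithm will guess this run. The rest of the proof bounds the memory that the run needs.

## 6. There are exponentially many heads

Consider the computations of $M$ that start with a one-symbol stack and read a prefix of a word of $Z$. Let $F$ be the set of all factors of the stack words occurring in them. Put
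$$H=\{\beta_1\beta_2:\ \beta_1\in\Gamma^*,\ |\beta_1|\le gN,\ \beta_2\in F\}.$$
This set is closed under prefixes. It has exponentially many elements, each of exponential length.

**Lemma 7.** *Every head $(q,\beta,z)$ in the canonical run has $z\in Z$ and $\beta\in H$.*

*Proof.* Round introduces pending words from $Z$, and $Z$ is closed under suffixes. The letter introduced by Read is consumed at once. So $z\in Z$.

We have $\beta\in F$ in each of the following situations:

- initially;
- after Pop, Round or Compare;
- for the side that was exiting, after Cross;
- after a Read during which the side's word $\beta$ becomes empty.

Tie retains a head, and Push replaces $\beta$ by a prefix. It therefore suffices to consider a side in a free position.

Go back to the last position at which this side's word belonged to $F$. Every step since then has been a Read that did not empty the word, or a Cross at which this side was the ready one. Consider one of these Reads, made when the word was $X\beta'$. Call it *open* if the word has not been reduced to $\beta'$ since.

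The current word is $\beta_1\beta_2$, where $\beta_2\in F$ and every symbol of $\beta_1$ was written by an open Read. So it is enough to show that at most $N$ Reads are open.

Let $v$ be a shortest word distinguishing the two current languages. For an open Read $i$, let $A_i$ be the side's top mode before it. Let $u_i$ be the word read from that step onwards. All steps are tight, so $u_iv$ is a shortest word distinguishing the two languages before step $i$.

The Tie choice for this side preceded the chosen Read, so it was not tight. By Lemma 4, the computation on $u_iv$ erases the symbol of $A_i$ after exactly $\|A_i\|_{p_i}$ letters, for some state $p_i$.

If $j$ is a later open Read, its erasing computation begins strictly later than that of $i$ and ends no later. Hence $\|A_j\|_{p_j}<\|A_i\|_{p_i}$. There are at most $N$ such values. ∎

Put
$$K=|Q|^2\,|\Gamma|\,|H|\,|Z|.$$
This number is exponential. In the canonical run it bounds the number of pairs consisting of a mode and a head. It also bounds the number of keys, and hence **every rank is at most $K$**.

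## 7. What lies above an asleep cell

The *columns* of a position are the lists $\pi\ell$, where $\pi$ is the private list of a side, together with all stored lists at any depth of nesting.

Inspection of the steps shows two facts. All cells in private and stored lists are asleep. Every asleep cell has positive rank.

Let $c$ be an asleep cell of rank $r$, and let $(\kappa,\pi)$ be its last entry. Define $\mathrm{low}(c)$ as the longest bottom segment of $\pi$ in which all ranks are less than $r$. If this is not all of $\pi$, let $\mathrm{guard}(c)$ be the cell of $\pi$ immediately above it. Its rank is at least $r$. Both notions depend only on the table of $c$.

**Lemma 8.** *Let $c$ be an asleep cell in a column of a reachable position. The list above $c$ in that column has one of two forms.*

- *(short) It is a bottom segment of $\mathrm{low}(c)$.*
- *(guarded) It is $\pi'\,c'\,\mathrm{low}(c)$ for some list $\pi'$ and cell $c'$, where $\mathrm{guard}(c)$ exists and its table is an initial segment of the table of $c'$.*

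*This also holds just before each application of the waking rule. That rule wakes exactly the short asleep cells of $\ell$.*

*Proof.* We use induction along the run. The initial position has no cells. We make three observations.

(i) Deleting top cells of a column preserves the assertion for the remaining cells. A guarded cell may become short.

(ii) If an awake cell $d$ lies above an asleep cell $c$, then $c$ is guarded, and $d$ is $c'$ or belongs to $\pi'$. This is because all cells of $\mathrm{low}(c)$ are asleep.

(iii) The waking rule wakes every short cell of $\ell$. If $c$ is guarded, then $c$ and all cells of $\mathrm{low}(c)$ have rank at most that of $c'$, so they stay asleep. Thus waking preserves the assertion, and afterwards every asleep cell of $\ell$ is guarded.

Now consider the steps.

Settling, Pop, Round, Tie, Read, and Cross at an asleep cell only delete top cells of columns, or duplicate or discard columns. Observation (i) applies.

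Push is taken from a tied position. By (iii), all asleep cells of $\ell$ are guarded. They remain guarded when a cell is added on top.

Compare takes place at an awake top cell $d$ of $\ell$. By (ii), the asleep cells of $\ell$ remain guarded whatever is placed above $d$. The cells of $\pi_0$ satisfy the assertion because the stored list $\pi_0$ was already a column.

Finally, consider Cross at an awake cell $d$. In the exiting side's column, $d$ is deleted. In the ready side's column, the list above $d$ is exactly its new last stored list, so $d$ is short or guarded by definition. The asleep cells below $d$ remain guarded by (ii), because the table of $d$ is only extended. The cells above $d$ are unaffected, and the new stored list is a copy of them. ∎

**Lemma 9.** *Consider a segment of a column that consists of asleep cells of rank at most $r$. Its cells of rank exactly $r$ have pairwise distinct tables.*

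*Proof.* Let $c$ be such a cell, and suppose that $d$ is the nearest cell of rank $r$ above it in the segment. Then $c$ is guarded, and $d$ is the cell $c'$ of Lemma 8.

The table of $d$ has $r$ entries. It extends the table of $\mathrm{guard}(c)$, which has at least $r$ entries. So these two tables are equal, and the table of $d$ is properly nested inside the table of $c$. Tables are finite objects, so their total sizes strictly decrease along the cells of rank $r$, going upwards. ∎

## 8. Episodes

An awake cell stays in its place in $\ell$, with unchanged table, until it is on top and is removed by Pop or Cross. An *episode* of a cell $c$ is a maximal interval of positions of the canonical run during which $c$ is awake. It begins in a tied position, when $c$ is pushed or woken. Its *rank* is the rank of $c$.

The *view* from $c$ is the position with the symbol of $c$ and all cells below $c$ erased. The table of $c$ is retained. During an episode, the view determines:

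- whether the position is final;
- the available choices, with their order and weights;
- whether the next step removes $c$, in which case it is the only available step;
- otherwise, the next view for each choice.

This is clear from Section 5.2. In particular, the waking of a cell depends only on that cell and the cells above it. What lies below $c$ affects only which choices are tight.

The *type* of an episode consists of its first view and the sequence of choices made between its positions. The type determines the rank, the length and the last view. If two different types have the same first view, then neither sequence of choices is a prefix of the other, because the view determines when an episode ends.

**Lemma 10.** *At most $|Q||Z|^2+1$ types of episodes have a given first view.*

*Proof.* Number these types $1,\dots,m$ in the lexicographic order of their sequences of choices. Let $k_i$ be the total weight of sequence $i$.

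Put $V=Q\times ZZ$, where $ZZ=\{zz':z,z'\in Z\}$. The set $ZZ$ is closed under suffixes. For a base $\alpha$, let $\sigma^{\alpha}$ substitute $L(p\alpha)/u$ for the variable $(p,u)$.

For $q\in Q$, $\gamma\in\Gamma^*$ and $u\in ZZ$, there is a context $E$ over $V$, independent of $\alpha$, such that
$$L(q\gamma\alpha)/u=E\sigma^{\alpha}.$$
Indeed, if the path $u$ meets a $p$-leaf of $[q\gamma]$ with a suffix $u'$ remaining, take the variable $(p,u')$. Otherwise take $[q\gamma]/u$ and rename each variable $p$ to $(p,\varepsilon)$.

Let $\alpha$ be the base of the viewing cell. Since pending inputs lie in $Z$, the preceding observation applies to the language $T$ of any side, and also to its quotients $T/w_{A,p}$. So, whether the last view of type $i$ is free or tied, there are contexts $S_i,T_i$ over $V$ such that every position with this view and base $\alpha$ has value
$$\mathrm{el}(S_i\sigma^{\alpha},T_i\sigma^{\alpha}).$$

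For each $j$, choose an episode of type $j$. Let $C_j$ be its first position, $e_j$ the value of $C_j$, and $\alpha_j$ the base of its cell. All the $C_j$ have the same view, so each sequence $i$ can be executed from each $C_j$. Since $C_j$ is $e_j$-safe, Lemma 6(a) gives
$$k_i+\mathrm{el}(S_i\sigma^{\alpha_j},T_i\sigma^{\alpha_j})\ge e_j.$$

Equality holds for $i=j$, because all steps are then tight.

Suppose that $i<j$. Sequence $i$ follows the canonical run from $C_j$ until it takes a choice that precedes the canonical one. That choice is not tight, so the inequality becomes strict there. It stays strict by Lemma 6(a).

Lemma 3 now gives $m\le|V|+1\le|Q||Z|^2+1$. ∎

## 9. Counting

Put
$$D=K\,(|Q||Z|^2+1),\qquad B=(K+1)\,D^{3^{K+1}}.$$
Since $K$ and $D$ are exponential, $B\le\exp_3(n^{O(1)})$.

**Lemma 11.** *At most $B$ distinct tables occur in the canonical run, and every column in it has length at most $2B^2$.*

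*Proof.* Define three quantities for the canonical run:

- $t_r$ is the number of distinct tables of rank $r$;
- $\eta_r$ is the number of types of episodes of rank $r$;
- $\lambda_r$ is one plus the greatest length of a column segment consisting of asleep cells of rank less than $r$.

We have $t_0\le1$ and $\lambda_0=1$. We claim that
$$\eta_r\le D\,t_r\lambda_r,\qquad t_{r+1}\le\eta_r,\qquad\lambda_{r+1}\le(t_r+1)\lambda_r.\tag{7}$$

*First inequality.* The first view of an episode of $c$ is tied. It consists of the table of $c$, a mode, a head, and the list above $c$.

If $r=0$, then $c$ has just been pushed and this list is empty. If $r>0$, then $c$ has just woken. By Lemma 8, the list above $c$ just before waking was a bottom segment of $\mathrm{low}(c)$. That segment is determined by the table of $c$ and by its length, which is less than $\lambda_r$. The waking rule then determines its new flags.

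So there are at most $Kt_r\lambda_r$ first views of rank $r$. Lemma 10 gives the inequality.

*Second inequality.* Every table of rank $r+1$ is first produced by a Cross that ends an episode of rank $r$. The last view of that episode determines the table.

*Third inequality.* By Lemma 9, a segment of asleep cells of rank at most $r$ contains at most $t_r$ cells of rank $r$. They divide the rest into at most $t_r+1$ pieces, each of length at most $\lambda_r-1$.

This proves (7). Since $D\ge2$, induction gives
$$t_r,\ \lambda_r\le D^{3^r},\qquad\eta_r\le D^{3^{r+1}}.$$
All ranks are at most $K$. Hence there are at most $B$ tables and at most $B$ types, and every segment of asleep cells has length less than $B$.

It remains to bound the number of awake cells in one position. Let $c$ and $c'$ be awake cells of equal rank, with $c'$ above $c$. When the current episode of $c$ began, no cell of that rank was above $c$. So the current episode of $c'$ began strictly later. It also ends no later than that of $c$. The two episodes therefore have different lengths, and hence different types.

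Episodes of different ranks also have different types. Thus a position has at most $B$ awake cells. Every column then has length at most $B+(B+1)(B-1)\le2B^2$. ∎

### Proof of Theorem 1

**(a)** The value of a position is determined by its heads, its mode $A$ if it is tied, and the one or two words $\bar\pi\bar\ell$. By Lemmas 7 and 11, the canonical run has at most
$$2K^2(|\Gamma|+1)^{4B^2}$$
distinct values.

Every step of the run has weight at most some exponential $W$. For Compare this follows from $\|p\beta\|_{p'}\le|\beta|(g+1)^N$ and $\beta\in H$.

The values decrease from $e_0$ to 0, by at most $W$ at each step. Therefore
$$e_0\le2WK^2(|\Gamma|+1)^{4B^2}\le\exp_4(n^{O(1)}).$$

**(b)** Simulate the checker nondeterministically, and accept on reaching a final position. The simulation does not compute values or test tightness.

Keep a dictionary containing each distinct table created so far exactly once. Represent a cell by its symbol, its flag, and the index of its table. When a table is created, compare it with those in the dictionary and add it only if it is new.

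On the canonical run the dictionary has at most $B$ tables. Each has at most $K$ entries. Each entry consists of a key of exponential length and a list of at most $2B^2$ cells. The current position and the work of settling also need only space polynomial in $B$. So the canonical run can be simulated within a fixed space bound $\exp_3(n^{O(1)})$. Reject any branch that exceeds this bound.

If the languages differ, the canonical run gives an accepting branch. If they are equal, no final position is reachable, by Section 5.3. Thus inequivalence is decidable in nondeterministic space $\exp_3(n^{O(1)})$. Savitch's theorem gives a deterministic algorithm with a bound of the same form. ∎

## 10. Proof of Corollary 2

**(a)** Let $P$ and $P'$ be pushdown systems as in [1], so that every transition carries an action. Suppose that $P'$ has at most one successor per action in each configuration. After adding a bottom symbol, we may assume that the applicable rules depend only on the mode.

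Let $b\ge1$ bound the number of rules of $P$ for one mode and action. Pad each nonempty list of such rules to length $b$ by repetition. Construct two DPDA over the letters $(a,i)$, where $a$ is an action and $1\le i\le b$.

- The first reads $(a,i)$ by applying the $i$-th applicable $a$-rule of $P$.
- The second reads $(a,i)$ by applying the $a$-rule of $P'$.

Each blocks if there is no such rule, and accepts every word it can read.

Suppose that the initial configurations are bisimilar. Since $P'$ has only one possible answer to any move, the configurations reached on a common word are again bisimilar. They enable the same actions, so the two languages are equal.

Conversely, suppose that the languages are equal. Then the pairs of configurations reached on common words form a bisimulation.

The reduction takes polynomial time, so Theorem 1 applies.

**(b)** We use the classical representation of a tree by its language of branches, due to Courcelle [5]. Consider a scheme with rules $G(x_1,\dots,x_k)\to t$. Build a DPDA whose states are the subterms of right-hand sides, together with a stop state. It starts at the right-hand side of the start symbol and moves as follows.

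- In state $G(t_1,\dots,t_k)$, with $G$ a nonterminal, it silently pushes this call and moves to the right-hand side of $G$.
- In state $x_i$, it silently pops a call $G(t_1,\dots,t_k)$ and moves to $t_i$.
- In state $f(t_1,\dots,t_k)$, with $f$ a terminal, it reads $(f,i)$ and moves to $t_i$, or reads $f$ and stops.

All states are accepting. The accepted language lists the finite labelled paths of the generated tree. So two schemes generate the same tree exactly when their automata are equivalent. The construction takes polynomial time, and Theorem 1 applies. ∎

The exact complexity of DPDA equivalence remains open. It is P-hard and, by Theorem 1, lies in 3-EXPSPACE.
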